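\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Int}{\operatorname{Int}}
\let\phi\varphi
\let\epsilon\varepsilon

\begin{document}

\title[Disjoint Lagrangian copies]{Infinitely many disjoint Lagrangian copies\\ of odd-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every closed manifold $L$ of odd dimension there is a complex projective manifold, with a K\"ahler form, which contains infinitely many pairwise disjoint Lagrangian submanifolds diffeomorphic to $L$. A closed symplectic manifold with this property was recently found for $L=S^3$ by Keating, Smith and Wemyss. As a consequence we determine, for every such $L$, the largest cardinality of a disjoint family of Lagrangian copies of $L$ in a closed symplectic manifold.
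\end{abstract}

\maketitle

\section*{Introduction}

Let $L$ be a closed connected $n$-manifold and let $(X,\omega)$ be a symplectic $2n$-manifold. By a \emph{copy} of $L$ in $X$ we mean an embedded Lagrangian submanifold diffeomorphic to $L$.

\begin{definition}
The manifold $L$ is repeatable if some closed symplectic manifold contains infinitely many pairwise disjoint copies of $L$.
\end{definition}

Which manifolds are repeatable? Two cases are elementary. If $L$ fibers over the circle then it carries a closed $1$-form without zeros, and the graphs of the small multiples of this form are disjoint copies of $L$ near any given copy. If $L$ is orientable and $\chi(L)\ne0$ then disjoint copies of $L$ are linearly independent in homology, because each of them has self-intersection $\pm\chi(L)$, and so $L$ is not repeatable.

In odd dimensions the intersection form gives no such bound. Nor can disjoint copies be found by perturbation when $b_1(L)=0$, since then every closed $1$-form on $L$ has a zero. For odd-dimensional spheres, Seidel \cite{Se14} obtained bounds by Floer theory in Liouville domains which admit a dilation. Whether a closed symplectic $6$-manifold can contain infinitely many disjoint Lagrangian spheres was an old question, answered only recently by Keating, Smith and Wemyss \cite[Proposition~6.11]{KSW26}: they proved that $S^3$ is repeatable. Their spheres are matching spheres for two torus fibrations whose monodromy has non-zero flux, so the construction depends on the decomposition of $S^3$ into two solid tori.

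We settle the problem for all odd-dimensional manifolds. The following notion takes the place of a fibration over the circle. For a map $f=(f_1,\dots,f_m):L\to\C^m-\{0\}$ and a point $x\in L$, put $I(x)=\{i\mid f_i(x)=0\}$ and let $k(x)$ be the least index which is not in $I(x)$.

\begin{definition}\label{polar/def}
The map $f$ is polar if, for every $x\in L$, the map $\big((f_i)_{i\in I(x)},\,\arg f_{k(x)}\big)$, with values in $\C^{I(x)}\times S^1$, is a submersion at $x$.
\end{definition}

For $m=1$ this says that $\arg f$ is a fibration. In general, a suitable combination $\sum a_i\,d\arg f_i$ is a closed $1$-form with poles along the submanifolds $f_i^{-1}(0)$, which we use instead of a closed $1$-form without zeros. Our first result says that the poles do no harm.

\begin{proposition}\label{criterion/thm}
Suppose that a closed connected manifold $L$ admits a polar map. Then there are a connected complex projective manifold $X$ and a K\"ahler form $\omega$ on $X$ such that $(X,\omega)$ contains infinitely many pairwise disjoint copies of $L$.
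\end{proposition}

Polar maps can be built from open books, and this leads to the main theorem.

\begin{theorem}\label{main/thm}
Let $L$ be a closed connected manifold of odd dimension, orientable or not. Then some connected complex projective manifold, with a suitable K\"ahler form, contains infinitely many pairwise disjoint copies of $L$. In particular $L$ is repeatable.
\end{theorem}

This applies for instance to all standard and exotic spheres of odd dimension, and to all hyperbolic homology $3$-spheres. To our knowledge the result is new for all of these, apart from $S^1$ and $S^3$, even without the K\"ahler condition.

\begin{corollary}\label{parity/cor}
Let $n\geq1$. All closed connected $n$-manifolds are repeatable if and only if $n$ is odd.
\end{corollary}

Together with a countability argument of Brendel, Chass\'e and C\^ot\'e \cite[Lemma~2.1]{BCC26}, the theorem gives the exact size of the largest disjoint families.

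\begin{corollary}\label{card/cor}
Let $L$ be a closed connected manifold of odd dimension. The largest cardinality of a family of pairwise disjoint copies of $L$ in a closed symplectic manifold is $2^{\aleph_0}$ if $L$ fibers over the circle, and $\aleph_0$ otherwise.
\end{corollary}

Section~\ref{prelim/sec} collects the known results on open books and Stein domains which we use. The proofs are in Section~\ref{proofs/sec}. In Section~\ref{remarks/sec} we comment on even dimensions and on the limits of the statements.

Manifolds and maps are smooth. We write $D$ for the open unit disk in $\C$, and $dd^c\rho=-d(d\rho\circ J)$ for a function $\rho$ on an almost complex manifold $(W,J)$. A function is \emph{exhausting} if it is proper and bounded below.

\section{Preliminaries}\label{prelim/sec}

An \emph{open book} on a closed manifold $L$ consists of a closed submanifold $B$ of codimension two (the binding), a tubular neighborhood $B\times\overline D$, and a submersion $\pi:L-B\to S^1\subset\C$ such that $\pi(b,z)=z/|z|$ on this neighborhood. Every closed manifold of odd dimension $n\geq3$ has an open book. For $n=3$ this is due to Alexander \cite{A23} in the orientable case and to Berstein and Edmonds \cite{BE79} in the non-orientable case. For $n\geq7$ it is due to Lawson \cite{L78}, and Quinn \cite{Q79} proved it for all odd $n\geq5$.

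On a cotangent bundle we use the symplectic form $\omega_{\rm can}=\sum dp_i\wedge dq_i$. A Riemannian metric on $M$ determines, through its Levi-Civita connection, an almost complex structure $J$ on $T^*M$ which is compatible with $\omega_{\rm can}$ and satisfies
$$\omega_{\rm can}=dd^c\rho_0,\qquad \rho_0(\xi)=|\xi|^2/2 .$$
For a Riemannian product, $J$ is the product structure. For an interval with metric $dr^2$ and dual coordinate $p$, we have $dd^cu=(\Delta u)\,dp\wedge dr$ for every function $u(r,p)$.

We refer to \cite{CE12} for Liouville, Weinstein and Stein domains. Recall that a Stein open subset $\Omega$ of a Stein space $Y$ is \emph{Runge} if the $\mathcal O(Y)$-hull of every compact subset of $\Omega$ is contained in $\Omega$. A holomorphic map from an open subset of an algebraic variety $A$ to an algebraic variety $P$ is \emph{Nash algebraic} if its graph lies in an algebraic subvariety of $A\times P$ of the same dimension as $A$. We need the following facts.

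\begin{itemize}
\item[(S1)] Every Weinstein structure on a compact domain is homotopic to the Weinstein structure of a Stein domain. Homotopic Liouville domains have exact symplectomorphic completions \cite[Theorem~1.1(a), Chapter~13 and Proposition~11.8]{CE12}.

\item[(S2)] A relatively compact Runge open set in a Stein manifold is biholomorphic to a Runge open set in an affine algebraic manifold (Stout \cite{St84}, see also \cite[Theorem~1.6]{DLS94}).

\item[(S3)] A holomorphic map from a Runge domain $\Omega$ in an affine algebraic manifold to a projective manifold is a uniform limit of Nash algebraic maps on each relatively compact domain of $\Omega$ (Demailly, Lempert and Shiffman \cite[Theorem~1.1]{DLS94}).

\item[(S4)] If $K$ is a holomorphically convex compact set in a Stein manifold and $U$ is an open neighborhood of $K$, then there is an exhausting strictly plurisubharmonic function which is negative on $K$ and positive outside $U$ \cite[Theorem~5.1.6]{H90}.
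\end{itemize}

\section{Proofs of main results}\label{proofs/sec}

We need four lemmas. The first one uses an open book on the binding of an open book, and so on. Such iterated open books occur in contact topology, see \cite{Ac17}.

\begin{lemma}\label{polar/lem}
Every closed manifold $L$ of dimension $2m-1$, connected or not, admits a polar map to $\C^m-\{0\}$.
\end{lemma}

\begin{proof}
For $m=1$ we map each component diffeomorphically onto $S^1$. Let $m\geq2$ and take an open book $(B,\pi)$ on $L$. By induction there is a polar map $g:B\to\C^{m-1}-\{0\}$. Both $g$ and the constant map $(1,\dots,1)$ are transverse to all the coordinate subspaces of $\C^{m-1}$, including $\{0\}$. By the relative transversality theorem there is a map $G:B\times[0,1]\to\C^{m-1}$, transverse to all these subspaces, such that $G(b,t)=g(b)$ for $t$ near $0$ and $G(b,t)=(1,\dots,1)$ for $t$ near $1$.

Choose a function $\mu$ on $[0,1]$, positive on $(0,1]$, with $\mu(t)=t$ near $0$ and $\mu(t)=1$ near $1$. Put
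$$f(b,z)=\Big(\mu(|z|)\frac z{|z|},\;G(b,|z|)\Big)\ \text{ on }B\times D,\qquad f=(\pi,1,\dots,1)\ \text{ elsewhere.}$$
Near $B$ we have $f(b,z)=(z,g(b))$, and $f_1\neq0$ outside $B$. So $f$ is smooth and does not vanish.

We check Definition~\ref{polar/def} at a point $x$. If $x\in B$, the condition follows from the one for $g$. If $x=(b,z)$ with $z\ne0$, then $k(x)=1$. In the coordinates $(b,|z|,\arg z)$ we have $\arg f_1=\arg z$, while the components of $f$ which vanish at $x$ depend only on $(b,|z|)$ and form a submersion at $x$ by the transversality of $G$. If $x\notin B\times D$, then $I(x)$ is empty and $\pi$ is a submersion.
\end{proof}

Next we turn a polar map into a system of product charts. Let $M\subset L\times\C^m$ be a closed submanifold, and write its points as $(x,w)$ with $w_i=r_ie^{\sqrt{-1}\,\theta_i}$. We say that $M$ is \emph{straight} if, whenever $(x,w)\in M$ and $w_i\in D$, the point obtained by replacing $w_i$ with any other point of $D$ is still in $M$. For $I\subset\{1,\dots,m\}$ put
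\begin{align*}
O_I&=\{(x,w)\in M\mid r_i<1\text{ for }i\in I,\ r_k>3/4\text{ for }k\notin I\},\\
N_I&=\{(x,w)\in M\mid r_i=0\text{ for }i\in I,\ r_k>3/4\text{ for }k\notin I\}.
\end{align*}
The sets $O_I$ form an open cover of $M$. If $M$ is straight, then $\Sigma_I=\{w_i=0\text{ for }i\in I\}$ is a submanifold of $M$, the set $N_I$ is open in $\Sigma_I$, and $O_I=N_I\times D^I$.

\begin{lemma}\label{straight/lem}
If a closed manifold $L$ admits a polar map to $\C^m-\{0\}$, then there are a straight submanifold $M\subset L\times\C^m$ diffeomorphic to $L$ and positive numbers $a_1,\dots,a_m$ such that, for every $I$, the closed $1$-form
$$\eta_I=\sum_{k\notin I}a_k\,d\theta_k\big|_{N_I}$$
has no zeros.
\end{lemma}

\begin{proof}
Let $f$ be the polar map. Choose a non-decreasing function $\lambda$ on $[0,\infty)$ which vanishes exactly on $[0,1]$ and equals $1$ on $[2,\infty)$, and put $\nu(z)=\lambda(|z|)z$. The map $\nu$ collapses $\overline D$ to $0$ and sends $\C-\overline D$ diffeomorphically onto $\C-\{0\}$, preserving the argument. For $t\in[0,1]$ put $\nu_t(z)=(1-t)\nu(z)+tz$ and
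$$M_t=\{(x,w)\in L\times\C^m\mid f_i(x)=\nu_t(w_i)\text{ for all }i\}.$$
For $t>0$ the map $\nu_t$ is a diffeomorphism, so these equations are regular and $M_t\cong L$. They are regular also for $t=0$. Indeed, at a point of $M_0$ we have $I(x)=\{i\mid r_i\leq1\}$, the map $(f_i)_{i\in I(x)}$ is a submersion at $x$, and $\nu$ is a local diffeomorphism at each of the remaining $w_k$. The union of the sets $M_t\times\{t\}$ is compact, so $M=M_0$ is diffeomorphic to $L$ by Ehresmann's theorem. Clearly $M$ is straight.

Suppose that $N_I$ is not empty. Since $f$ does not vanish, there is a least index $k\notin I$. We claim that $d\theta_k|_{\Sigma_I}$ is non-zero at every point $(x,w)$ of the compact set $\overline{N_I}$. Note that $I\subset I(x)$. If $k\in I(x)$, then the rotation of $w_k$ gives a curve in $\Sigma_I$ along which $d\theta_k\ne0$. If $k\notin I(x)$, then $k=k(x)$. By Definition~\ref{polar/def} there is a curve through $x$ on which $f_i=0$ for $i\in I(x)$ and along which $d\arg f_k\ne0$. Near $x$ it lifts to $\Sigma_I$, with $w_i$ constant for $i\in I(x)$ and $w_i=\nu^{-1}(f_i)$ for $i\notin I(x)$. On the lift $\theta_k=\arg f_k$, and the claim follows.

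Put $a_i=a^i$. As $a\to0$, the form $a^{-k}\eta_I$ converges to $d\theta_k$ uniformly on $\overline{N_I}$. There are finitely many sets $I$, so any sufficiently small $a>0$ will do.
\end{proof}

The graph of a non-zero multiple of $d\theta$ over an annulus does not extend over the disk. The next lemma provides the paths with which we will close up infinitely many such graphs by Lagrangian disks. The idea of changing the flux of a vanishing circle by moving it around loops in the base is the one used in \cite[Section~6]{KSW26}. We need the paths to stay in a compact set and the flux to stay bounded, and for this reason we allow the paths to be immersed.

Let $S$ be the strip $(0,1)\times\R$, with coordinates $(r,p)$, punctured at the two points $(1/2,\pm1)$. Fix a closed $1$-form $\alpha$ on $S$ which is supported in $\{1/3\leq r\leq2/3\}$ and has periods $1$ and $\sqrt2$ around the punctures. For instance, take a combination of closed forms supported near the two vertical rays which go from the punctures to infinity.

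\begin{lemma}\label{paths/lem}
There are immersions $\gamma_j:(0,1)\to S$, $j\geq0$, with the following properties, where $h_j(t)=-\int_0^t\gamma_j^*\alpha$:
\begin{itemize}
\item[$(1)$] $\gamma_j(t)=(t,0)$ for $t\leq1/4$ and for $t\geq3/4$;
\item[$(2)$] the arcs $\gamma_j([1/4,3/4])$ lie in one compact subset of $S\cap\{1/4\leq r\leq3/4\}$, and the functions $h_j$ are bounded independently of $j$;
\item[$(3)$] each map $(\gamma_j,h_j):(0,1)\to S\times\R$ is injective;
\item[$(4)$] the numbers $c_j=h_j(3/4)$ are pairwise distinct.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S_0$ be $[1/4,3/4]\times(-2,2)$ with two small closed disks around the punctures removed. Take loops $\ell_+$ and $\ell_-$ in $S_0$, based at $(1/2,0)$, over which the integral of $-\alpha$ is $1$ and $-\sqrt2$ respectively. Define $\sigma_0=0$ and
$$\sigma_{j+1}=\begin{cases}\sigma_j+1&\text{if }\sigma_j\leq0,\\ \sigma_j-\sqrt2&\text{if }\sigma_j>0.\end{cases}$$
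These numbers lie in $[-\sqrt2,1]$, and they are pairwise distinct because $\sqrt2$ is irrational. They are the partial sums of the periods of $-\alpha$ along an infinite word in $\ell_+$ and $\ell_-$. Let $\gamma'_j$ be the path which goes along the axis $p=0$ from $(1/4,0)$ to $(1/2,0)$, follows the first $j$ letters of this word, and continues along the axis to $(3/4,0)$.

Let $\widetilde S\to S$ be the covering associated to the kernel of the period homomorphism of $\alpha$. Fix a point $*$ over $(1/4,0)$, and let $h$ be the primitive of $-\alpha$ on $\widetilde S$ which vanishes at $*$. The function $h$ is injective on each fiber of the covering. For some $R$ independent of $j$, the lift of $\gamma'_j$ which starts at $*$ stays in the part of $\{|h|<R\}$ lying over $S_0$. The component of this part which contains $*$ is a connected surface with boundary, and the endpoints of the lift are distinct points of its boundary. Join them in this surface by a properly embedded smooth arc which lies over the axis near its ends. Project the arc to $S$, prolong it along the axis, and parametrize it as in $(1)$.

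The resulting immersion $\gamma_j$ satisfies $(1)$ and $(2)$. It satisfies $(3)$ because its lift is injective and $h_j$ is the restriction of $h$ to the lift. Finally $c_j=c_0+\sigma_j$, which gives $(4)$.
\end{proof}

The last lemma is a variant of the embedding theorem of Lisca and Mati\'c \cite{LM97}, which also rests on algebraic approximation. The additional point is that all the second cohomology classes have to extend.

\begin{lemma}\label{closing/lem}
Let $(W,J)$ be a connected almost complex manifold, and let $\rho$ be an exhausting function such that $\omega_0=dd^c\rho$ tames $J$. Let $K\subset W$ be compact and let $\beta$ be a closed $2$-form on $W$. Then there is a connected complex projective manifold $X$, of the same dimension as $W$, with the following property. For every sufficiently small $\delta>0$, a neighborhood of $K$ with the form $\omega_0+\delta\beta$ embeds symplectically in $X$ endowed with some K\"ahler form.
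\end{lemma}

\begin{proof}
\noindent\emph{Step I: a Stein domain.} Take a regular value $R$ of $\rho$ so large that $K$ lies in the interior of one component $V$ of $\{\rho\leq R\}$. The Liouville field $Z$ of $-d\rho\circ J$ satisfies $d\rho(Z)=\omega_0(Z,JZ)$. Hence $V$ is a Liouville domain, and a $C^2$-small perturbation of $\rho$ to a Morse function deforms it to a Weinstein domain. By (S1) its completion is symplectomorphic to that of a Stein domain $(V',\phi)$. We compose with the backward Liouville flow and multiply $\phi$ by a positive constant. This gives a symplectic embedding
$$(V,\omega_0)\to(\Int V',dd^c\phi)$$
which is a homotopy equivalence, and we regard it as an inclusion. Choose sublevel sets of $\phi$
$$V\subset\Int K'\subset K'\subset\Omega_0\Subset\Omega\Subset\Int V',$$
with $K'$ compact and $\Omega_0,\Omega$ open, whose levels are so close to that of $\partial V'$ that all three sets are homotopy equivalent to $V'$ by inclusion. Then $\Omega$ is Runge in $\Int V'$, and $K'$ is holomorphically convex in $\Omega$.

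\medskip
\noindent\emph{Step II: algebraic approximation.} By (S2) we can regard $\Omega$ as a Runge domain in a connected affine algebraic manifold $A$. Every integral class in the second cohomology of the Stein manifold $\Int V'$ is the first Chern class of a holomorphic line bundle, and this bundle is generated over $\Omega$ by finitely many sections. So there is a holomorphic map $g$ from $\Omega$ to a product $P$ of projective spaces such that $g^*:H^2(P;\R)\to H^2(\Omega_0;\R)$ is surjective. By (S3) we can replace $g$ with a Nash algebraic map $\Omega_0\to P$ with the same property. Its graph lies in an irreducible subvariety $G\subset A\times P$ which is generically finite over $A$.

Let $q:A'\to A$ be the normalization of $A$ in the function field of $G$. Then $A'$ is a normal affine variety, $q$ is finite, and $A'$ is isomorphic to $G$ over a dense Zariski open subset of $A$. Over the part of $\Omega_0$ in this subset, the graph of $g$ gives a holomorphic section of $q$. By the Riemann extension theorem it extends to a section $s:\Omega_0\to A'$. Its image is a closed analytic subset of full dimension in the normal space $q^{-1}(\Omega_0)$, hence it is a connected component. So $s$ is an open embedding into the smooth locus of $A'$. The compact set $q^{-1}(K')$ is holomorphically convex in $A'$. By the Oka--Weil theorem the same is true for its open and closed subset $s(K')$. From now on we identify $\Omega_0$ with $s(\Omega_0)$. Then $g$ is the restriction of a rational map from $A'$ to $P$.

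Let $e_1,\dots,e_l$ generate the ideal of the singular locus of $A'$. They have no common zero on the Stein manifold $\Omega_0$, so $1=\sum b_ie_i$ with $b_i$ holomorphic on $\Omega_0$. Approximating the $b_i$ on $K'$ by regular functions, we get a regular function $e$ on $A'$ which vanishes on the singular locus and has no zeros on $K'$. Then $A''=\{e\ne0\}$ is a smooth affine variety in which $K'$ is holomorphically convex.

Embed $A''$ as a closed subvariety of an affine space, and resolve its projective closure by blow-ups with centers at infinity. We get a connected projective manifold $X\supset A''$. If $H$ is the pullback of the hyperplane at infinity, there is an exceptional divisor $E$ such that, for large $N$, the divisor $NH-E$ is ample and effective with support $X-A''$. Hence $A''$ has an exhausting function $\psi$ such that $dd^c\psi$ extends to a K\"ahler form on $X$.

The rational map from $X$ to $P$ is defined outside a subset of complex codimension at least two, so the pullbacks of the line bundles of $P$ extend to $X$. Their Chern classes span $H^2(V;\R)$. It follows that there is a closed real $(1,1)$-form $\beta'$ on $X$ such that $\beta'-\beta=d\tau$ on $V$, for some $1$-form $\tau$.

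\medskip
\noindent\emph{Step III: the K\"ahler form.} Let $U$ be an open neighborhood of $K'$ which is relatively compact in $\Omega_0\cap A''$, and let $\phi_0$ be the function on $A''$ given by (S4). Choose $b<0$ with $\phi_0<b$ on $K'$, and a convex function $\chi$ which vanishes on $(-\infty,b]$ and has $\chi'>0$ on $(b,\infty)$. Choose also a cut-off function $\zeta$ which is supported in $U$ and equals $1$ near the compact set $\{\phi_0\leq b\}$. For large $C$, the function $\phi_1=\zeta\phi+C\,\chi\circ\phi_0$ is strictly plurisubharmonic on $A''$ and equals $\phi$ near $K'$.

Take $t$ with $K'\subset\{\psi<t\}$. For large $C'$, the function $\psi_1=C'(\psi-t-1)$ is less than $\phi_1-1$ on $\{\psi\leq t\}$ and greater than $\phi_1+1$ near $\{\psi=t+2\}$. Take a regularized maximum of $\phi_1$ and $\psi_1$ on $\{\psi\leq t+2\}$, and extend it by $\psi_1$ to the rest of $A''$. Applying $dd^c$ we get a form which extends to a K\"ahler form $\kappa$ on $X$, and $\kappa=dd^c\phi=\omega_0$ on $V$.

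Finally, let $\zeta'$ be a cut-off function which is supported in $\Int V$ and equals $1$ near $K$. For small $\delta$ the form $\kappa+\delta\beta'$ is K\"ahler, and all the forms
$$\kappa+\delta\beta'-t\,\delta\,d(\zeta'\tau),\qquad t\in[0,1],$$
are symplectic. The one with $t=1$ equals $\omega_0+\delta\beta$ near $K$. By Moser's theorem it is isomorphic to $\kappa+\delta\beta'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion/thm}]
\noindent\emph{Step I: the four-dimensional model.} Fix a Riemannian metric on $\C$ which equals $dr^2+d\theta^2$ on $\{1/4\leq r\leq3/4\}$. Over $D-\{0\}$ we use the coordinates $(r,p,\theta,v)$ on $T^*D$, in which $\omega_{\rm can}=dp\wedge dr+dv\wedge d\theta$. Put
$$Y=T^*D-\{r=1/2,\ p=\pm1\}.$$
Take a function $u\geq0$ on $S$ which vanishes outside two small disks around the punctures and equals minus the logarithm of the Euclidean distance near each puncture. Then $\Delta u$ is bounded, and we fix $\epsilon>0$ such that $1+\epsilon\Delta u>0$. We pull back $u$ and $\alpha$ to $Y$ by $(r,p)$, and extend them by zero over $r=0$. The form $dd^c(\rho_0+\epsilon u)$ tames $J$ on $Y$, because it equals $(1+\epsilon\Delta u)\,dp\wedge dr+dv\wedge d\theta$ over the annulus $\{1/4\leq r\leq3/4\}$ and $\omega_{\rm can}$ elsewhere. For $s\in\R$ consider the closed form
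$$\omega^Y_s=dd^c(\rho_0+\epsilon u)+s\,\alpha\wedge d\theta .$$
Over $D-\{0\}$ it is given by
\begin{equation}\label{model/eq}
\omega^Y_s=(1+\epsilon\Delta u)\,dp\wedge dr+(dv+s\alpha)\wedge d\theta .
\end{equation}

With the notation of Lemma~\ref{paths/lem}, define $e_j^s:D\to Y$ by sending the point with polar coordinates $(t,\theta)$ to
$$(r,p,\theta,v)=\big(\gamma_j(t),\,\theta,\,s\,h_j(t)\big).$$
For $t\leq1/4$ this is the zero section, so it extends smoothly to the center. The map $e^s_j$ has the following properties.
\begin{itemize}
\item[(a)] On $\{t\geq3/4\}$ it is the section $s\,c_j\,d\theta$. It sends $\{t\leq3/4\}$ into the part of $Y$ over $\{r\leq3/4\}$.
\item[(b)] If $s\ne0$ it is an injective immersion, by Lemma~\ref{paths/lem}$(3)$.
\item[(c)] $(e_j^s)^*\omega^Y_s=0$. This follows from \eqref{model/eq}, since $dh_j+\gamma_j^*\alpha=0$.
\end{itemize}

\medskip
\noindent\emph{Step II: the open symplectic manifold.} Let $M\cong L$ and $a_1,\dots,a_m$ be given by Lemma~\ref{straight/lem}. Endow $L\times\C^m$ with the product of any metric on $L$ and the above metric on each factor $\C$. For the induced metric on $M$, each $O_I=N_I\times D^I$ is a Riemannian product.

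Over $\{0<r_i<1\}$ the vector field $\partial/\partial r_i$ is tangent to $M$. Let $p_i$ be the corresponding function on $T^*M$. Let $W$ be obtained from $T^*M$ by removing the closed submanifolds $\{r_i=1/2,\ p_i=\pm1\}$ for $i=1,\dots,m$. These have codimension two, so $W$ is connected. Let $u_i$ and $\alpha_i$ be the pullbacks of $u$ and $\alpha$ by $(r_i,p_i)$, extended by zero to $W$. Put
$$\rho=\rho_0+\epsilon\sum_iu_i,\qquad\omega_0=dd^c\rho,\qquad\beta=\sum_ia_i\,\alpha_i\wedge d\theta_i .$$
The function $\rho$ is exhausting, since $u_i\geq0$ and $u_i$ tends to $+\infty$ at the submanifolds removed for the index $i$. The form $\beta$ is closed.

Let $W_I$ be the part of $W$ over $O_I$. On $W_I$ the terms $u_k$ and $\alpha_k$ with $k\notin I$ vanish, because $r_k>3/4$. Therefore, for every $\delta$,
\begin{equation}\label{product/eq}
(W_I,\ \omega_0+\delta\beta)=(T^*N_I,\ \omega_{\rm can})\times\prod_{i\in I}\big(Y,\ \omega^Y_{\delta a_i}\big),
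\end{equation}
and $J$ is the product almost complex structure. In particular $\omega_0$ tames $J$.

\medskip
\noindent\emph{Step III: the copies of $L$.} For $0<\delta\leq1$ and $j\geq0$, define $\iota_j^\delta:M\to W$ on $O_I=N_I\times D^I$ by
\begin{equation}\label{copies/eq}
\iota^\delta_j\big(y,(w_i)_{i\in I}\big)=\Big(\delta\,c_j\,\eta_I(y),\ \big(e_j^{\delta a_i}(w_i)\big)_{i\in I}\Big)\in T^*N_I\times Y^I=W_I .
\end{equation}
We check that these formulas agree on the overlaps. Suppose that a point of $O_I$ has $r_i>3/4$ for some $i\in I$. Then it lies also in $O_{I-\{i\}}$. By (a), the factor $e_j^{\delta a_i}(w_i)$ is the covector $\delta c_ja_i\,d\theta_i$ at $w_i$, and $a_i\,d\theta_i$ is exactly the term by which $\eta_{I-\{i\}}$ differs from $\eta_I$. So the formulas for $I$ and $I-\{i\}$ agree at this point. Removing indices one at a time, we see that on $O_I\cap O_{I'}$ both formulas agree with the one for $I\cap I'$.

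By (a), the preimage of $W_I$ under $\iota^\delta_j$ is exactly $O_I$. By (b), the restriction of $\iota^\delta_j$ to $O_I$ is an injective immersion. Since the $W_I$ cover $W$ and $M$ is compact, $\iota^\delta_j$ is an embedding. The form $\omega_0+\delta\beta$ vanishes on its image, by \eqref{product/eq}, by (c), and because $\eta_I$ is closed.

Suppose that the images of $\iota^\delta_j$ and $\iota^\delta_{j'}$ have a common point. It lies in some $W_I$. Comparing the components in $T^*N_I$ in \eqref{copies/eq}, we find a point $y\in N_I$ such that $c_j\eta_I(y)=c_{j'}\eta_I(y)$. Since $\eta_I(y)\ne0$ we get $c_j=c_{j'}$, and so $j=j'$. Hence, for fixed $\delta$, the images are pairwise disjoint.

\medskip
\noindent\emph{Step IV: closing up.} The forms $\eta_I$ are bounded. By Lemma~\ref{paths/lem}$(2)$, the function $\rho$ is then bounded on $\iota_j^\delta(M)$ independently of $j$ and of $\delta\in(0,1]$. So all these submanifolds lie in one compact set $K\subset W$. Apply Lemma~\ref{closing/lem} to $K$ and $\beta$, and fix a sufficiently small $\delta\in(0,1]$. The submanifolds $\iota^\delta_j(M)$, $j\geq0$, become pairwise disjoint copies of $L$ in a connected projective manifold with a K\"ahler form.
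\end{proof}

\begin{proof}[Proof of Theorem~\ref{main/thm}]
By Lemma~\ref{polar/lem} the manifold $L$ admits a polar map, so Proposition~\ref{criterion/thm} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{parity/cor}]
For odd $n$ this is Theorem~\ref{main/thm}. For even $n$, disjoint Lagrangian $n$-spheres in a closed symplectic manifold $X$ are mutually orthogonal and have self-intersection $\pm2$. So their number is at most $b_n(X)$, and $S^n$ is not repeatable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{card/cor}]
Theorem~\ref{main/thm} gives an infinite family, and no family has more than $2^{\aleph_0}$ members. If $L$ fibers over the circle, take a copy of $L$ in a closed symplectic manifold and a closed $1$-form on it without zeros. In a Weinstein neighborhood, the graphs of the small multiples of this form give $2^{\aleph_0}$ disjoint copies.

For the converse we argue as in \cite{BCC26}. Suppose that $X$ contains uncountably many disjoint copies of $L$, and parametrize each of them. Since $C^\infty(L,X)$ is second countable, one of these parametrizations is a limit of others. So some copy is the graph of a closed $1$-form in a Weinstein neighborhood of another one. The form has no zeros because the two copies are disjoint. By Tischler's theorem \cite{T70}, a closed manifold with such a form fibers over the circle.
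\end{proof}

\section{Final remarks}\label{remarks/sec}

\begin{remark}
The composition of a submersion with a polar map is polar. Hence Proposition~\ref{criterion/thm} applies to every closed connected manifold which fibers over an odd-dimensional one, and this includes many simply connected manifolds of even dimension. We do not settle the even-dimensional case. In particular we do not know whether every closed orientable manifold with $\chi=0$ is repeatable.
\end{remark}

\begin{remark}
Lemma~\ref{paths/lem} uses two rationally independent periods, and we do not claim that the K\"ahler class in Theorem~\ref{main/thm} can be taken to be rational. The construction also needs $\delta\neq0$, so it gives no information on disjoint exact Lagrangians in Liouville domains, which is the setting of \cite{Se14}.
\end{remark}

In the Lagrangian packing problem one asks in addition that the disjoint copies be Hamiltonian isotopic. Infinite packings of this kind are known for certain tori, see \cite{BS24} and the references in \cite{BCC26}. They require the Lagrangian to be displaceable, which is a condition of a different nature. We do not claim that the copies in Theorem~\ref{main/thm} are Hamiltonian isotopic, or that they are related by symplectomorphisms of $X$.

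\end{document}
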